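\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sD}{\mathsf D}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1:}}
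\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{The Navier--Stokes equations are Kupka--Smale for generic steady forces localized on an arbitrarily small subdomain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the Navier--Stokes equations on a smooth bounded domain of dimension $d=2,3$, with the no-slip condition and a time-independent body force. The nonlinearity, the viscosity and the domain are fixed. Only the force may be changed, and only on an arbitrarily small open set. We prove that, for a generic such force, all equilibria and all periodic orbits are hyperbolic, and all orbits connecting them are transversal. The exceptional forces lie in countably many zero sets of nontrivial analytic functions. In particular, for a generic force the conclusion holds at all but countably many viscosities. As in the stabilization theory of Lasiecka, Priyasad and Triggiani \cite{LPT}, a rank condition for localized forces is obtained from unique continuation for an overdetermined adjoint problem. Here, however, only a time average of the adjoint state is known to vanish. We recover its pointwise strain by differentiating that information repeatedly along rapidly oscillating steady forces.
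\end{abstract}

\section{Introduction}

\subsection{Steadily forced Navier--Stokes equations}

Let $\Omega\subset\R^d$, $d=2,3$, be a bounded connected open set with smooth boundary. Let $\omega\subset\Omega$ be any nonempty open set; the choice $\omega=\Omega$ is allowed. Fix $\nu>0$ and a background force $f_0\in L^2(\Omega)^d\cap C^\infty(\Omega)^d$, possibly zero. We study
\begin{equation}\label{NS}
\left\{\begin{aligned}
u_t-\nu\Delta u+(u\cdot\nabla)u+\nabla\pi&=f_0(x)+g(x)&&\text{in }\Omega,\\
\dv u&=0&&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
The parameter $g$ belongs to $X=L^2(\omega)^d$ and is extended by zero to $\Omega$.

\head{Notation:} $E\varphi=\frac12(\nabla\varphi+\nabla\varphi^{T})$ is the strain of a vector field $\varphi$. The dot product on $\C^d$ is bilinear. Repeated spatial indices are summed. Analytic means real analytic, and $\pi$ denotes a pressure which may change from one equation to the next.

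\head{Motivation: what can a steady force remove?} The Kupka--Smale theorem \cite{Ku,Sm} says that a generic vector field on a compact manifold has only hyperbolic equilibria and periodic orbits, with transversal connections. Genericity statements of this kind underlie the dynamical-systems picture of the onset of turbulence \cite{RT}. They do not apply directly to \eqref{NS}, whose vector field cannot be perturbed at will. Foias and Temam \cite{FT} showed that, for a generic force, the equilibria are nondegenerate and finite in number. We ask whether the whole Kupka--Smale theorem holds with the same parameter.

The obstacle is that $g$ depends neither on time nor on the state. It cannot be concentrated near one point of an orbit. If a nonzero adjoint solution $\varphi$ witnesses a degeneracy, the first-order effect of a change $\dot g$ of the force is
\begin{equation}\label{melnikov}
\int_\omega \dot g(x)\cdot\Big(\int\varphi(t,x)\,dt\Big)dx .
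\end{equation}
When $\varphi$ is stationary, unique continuation shows that \eqref{melnikov} is nonzero for some $\dot g$. This is the mechanism that yields the Kalman rank condition in \cite{LPT}. Along a time-dependent orbit, the average of $\varphi$ satisfies no closed equation, and unique continuation says nothing about it.

\subsection{The abstract model, its linearization and the adjoint problem}

Let $H$ and $V$ be the closures of the solenoidal fields of $C_c^\infty(\Omega)^d$ in $L^2$ and $H^1_0$. Let $\PP$ be the Helmholtz projection, $A=-\PP\Delta$ the Stokes operator, and $B(u,w)=\PP[(u\cdot\nabla)w]$. Then \eqref{NS} becomes
\begin{equation}\label{abs}
u_t+\nu Au+B(u,u)=\PP(f_0+g).
\end{equation}
Its strong solutions define a local semiflow $\cS_g(t)$ on $V$. All solutions in this paper are strong; no global regularity is assumed when $d=3$. The linearized operator and its formal adjoint are
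\[
L_uw=\nu Aw+B(u,w)+B(w,u),\qquad L_u^\dagger\varphi=\nu A\varphi-2\PP[(E\varphi)u].
\]
In PDE form, the adjoint equation $-\varphi_t+L_u^\dagger\varphi=0$ reads
\begin{equation}\label{adj}
-\varphi_t-\nu\Delta\varphi-2(E\varphi)u+\nabla\pi=0,\qquad \dv\varphi=0,\qquad \varphi|_{\partial\Omega}=0 .
\end{equation}
Note that $2(E\varphi)u=(u\cdot\nabla)\varphi-\varphi_j\nabla u_j+\nabla(u\cdot\varphi)$.

\subsection{A precise description of the goal}

A \emph{critical element} is an equilibrium or a nonconstant periodic orbit. An equilibrium $u$ is \emph{hyperbolic} if $L_u$ has no eigenvalue on $i\R$. A periodic orbit of least period $T$ is \emph{hyperbolic} if $1$ is an algebraically simple eigenvalue of $D\cS_g(T)(u(0))$ and no other eigenvalue has modulus one.

A \emph{connecting orbit} is a solution $u:\R\to V$, neither stationary nor periodic, whose distance to a critical element $\Gamma_\pm$ tends to zero as $t\to\pm\infty$. The case $\Gamma_-=\Gamma_+$ is included. Hyperbolic critical elements have local unstable manifolds of finite dimension and local stable manifolds of finite codimension \cite{He1}. A connecting orbit between them is \emph{transversal} if, for large $t$,
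\begin{equation}\label{transv}
D\cS_g(2t)(u(-t))\,T_{u(-t)}W^u_{\rm loc}(\Gamma_-)+T_{u(t)}W^s_{\rm loc}(\Gamma_+)=V.
\end{equation}

\begin{dfn}
The force $g$ is \emph{Kupka--Smale} if every critical element of \eqref{NS} is hyperbolic and every connecting orbit is transversal.
\end{dfn}

\begin{dfn}
A subset of $X$ is \emph{thin} if it is contained in a countable union of sets $\{g\in\cV:e(g)=0\}$, where $\cV\subset X$ is an open ball and $e:\cV\to\R$ is analytic and not identically zero.
\end{dfn}

Our goal is to show that the forces which are not Kupka--Smale form a thin set.

\subsection{Unique continuation properties}

Two Unique Continuation Properties (UCP) will be used. The first is known; see \cite{FL,Fa}. The second is an easy consequence. Both are proved in Appendix \ref{appB}.

\begin{thm}\label{UCP1}
Let $I$ be an open interval. Let the fields $w,b$ and the matrix $C$ be smooth on $I\times\Omega$, and suppose that
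\[
\pm w_t-\nu\Delta w+(b\cdot\nabla)w+Cw+\nabla\pi=0,\qquad\dv w=0 .
\]
If $w=0$ on $I\times O$ for some ball $O\subset\Omega$, then $w=0$ on $I\times\Omega$.
\end{thm}

\begin{thm}[UCP from the strain]\label{UCP2}
Let $u$ and $\varphi$ be smooth on $\R\times\Omega$, with $\varphi(t)\in V$, and let \eqref{adj} hold. If $E\varphi=0$ on $\R\times\omega$, then $\varphi=0$.
\end{thm}

\section{Main results}

\subsection{The Kupka--Smale property outside a thin set of localized steady forces}

\begin{thm}\label{main}
Let $d=2,3$, and let $\Omega,\omega,\nu,f_0$ be as above. There is a thin set $\mathcal N\subset L^2(\omega)^d$ such that, for every $g\notin\mathcal N$:
\begin{enumerate}[(i)]
\item every equilibrium of \eqref{NS} is hyperbolic;
\item every periodic orbit of \eqref{NS} is hyperbolic;
\item every connecting orbit of \eqref{NS}, heteroclinic or homoclinic, is transversal.
\end{enumerate}
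\end{thm}

The proof occupies Sections \ref{sec3}--\ref{sec6}.

\begin{rmk}
Both summands in \eqref{transv} contain $u_t(t)\ne0$. Hence, for $g\notin\mathcal N$, the number of unstable eigenvalues drops strictly along every orbit connecting two equilibria. There are then no homoclinic loops to an equilibrium and no heteroclinic cycles of equilibria.
\end{rmk}

\subsection{Baire genericity, full measure, and one-parameter families}

\begin{thm}\label{cor}
Let $Y$ be a Fr\'echet space continuously and densely embedded in $X$. Examples are $X$ itself, $H^k_0(\omega)^d$, and, when $\omega=\Omega$, $C^\infty(\overline\Omega)^d$.
\begin{enumerate}[(i)]
\item The Kupka--Smale forces are residual in $Y$.
\item Almost every $g$ is Kupka--Smale for each Gaussian measure on $X$ with full support.
\item For $g$ in a residual subset of $Y$, the force $sg$ is Kupka--Smale for all but countably many $s\in\R$.
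\item If $f_0=0$, then for $g$ in a residual subset of $Y$, the force $g$ is Kupka--Smale for all but countably many viscosities $\nu>0$.
\end{enumerate}
\end{thm}

This is deduced from Theorem \ref{main} in Section \ref{sec7}.

\subsection{Comparison with the literature}

\noindent\textbf{1.} The closest results for fluids are those of Foias and Temam \cite{FT}, for generic forces, and of Saut and Temam \cite{ST}, for generic boundary data. For autonomous equations they exclude the eigenvalue zero at an equilibrium. To our knowledge, parts (ii) and (iii) of Theorem \ref{main} were open even for $d=2$ and $\omega=\Omega$. The recent preprint \cite{Ch} establishes one hyperbolic periodic orbit with a transversal homoclinic orbit, on the two-dimensional torus, for a specific force and viscosity. Theorem \ref{main} does not assert that such orbits exist. It concerns all those that do, for generic data.

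\medskip\noindent\textbf{2.} For scalar parabolic equations, transversality is automatic on an interval \cite{He2}. Generic results are due to Brunovsk\'y and Pol\'a\v cik \cite{BP} in the gradient case, to Joly and Raugel \cite{JR} on the circle, and to Brunovsk\'y, Joly and Raugel \cite{BJR} for connecting orbits in any dimension. In these works the parameter is an arbitrary nonlinearity, $f(x,u)$ or $f(x,u,\nabla u)$. Sections \ref{sec4} and \ref{sec5} make up for the absence of such a parameter. The idea in Section \ref{sec6} of separating the points of an orbit by their jets at a single point $x$ comes from \cite{BP,BJR}.

\medskip\noindent\textbf{3.} The starting point of our method is \cite{LPT}, which builds on \cite{BT}. There a spectral problem is reduced to a finite-dimensional rank condition for forces supported in $\omega$. Failure of that condition gives an overdetermined adjoint solution, which a UCP excludes. Moreover, only part of the adjoint state is observed, and the structure of the equations supplies the rest. We follow this scheme, with the time average as the observed part and the convective term as the structure.

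\medskip\noindent\textbf{4.} Three further ideas are borrowed. Rapidly oscillating perturbations were used in genericity proofs by Henry \cite{He3}. Complex null covectors are familiar from the Calder\'on problem \cite{SU}. That small-scale forcing creates a stress which depends nonlinearly on the large-scale velocity is known in physics \cite{FSS}. The new ingredient is Theorem \ref{moments}: if the mean of the adjoint state vanishes for an open set of forces, then so do all moments of its strain against the jets of the flow.

\section{First part of the proof of Theorem \ref{main}. Reduction to an overdetermined family of adjoint problems}\label{sec3}

\noindent\textbf{Orientation:} We show that, if Theorem \ref{main} fails, then one degeneracy persists smoothly over a whole ball of forces. Along such a family the adjoint state has zero mean on $\omega$. To treat neutral eigenvalues, the corresponding eigenfunctions are included in the state.

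For $k\in\{0,1,2\}$, consider $U=(u,v_1,\dots,v_k)$ and $\Phi=(\chi,\psi_1,\dots,\psi_k)$, where $u$ solves \eqref{abs} and
\begin{equation}\label{ext}
\partial_tv_i+L_uv_i=0,\qquad -\partial_t\psi_i+L_u^\dagger\psi_i=0,\qquad -\chi_t+L_u^\dagger\chi=2\sum_{i=1}^k\PP[(E\psi_i)v_i].
\end{equation}
Fix $\vartheta\in C_c^\infty(\R)$ with $\sum_{n\in\mathbb Z}\vartheta(t+n)=1$. Integrating a $T$-periodic function against $\vartheta(t/T)$ gives its integral over one period.

\begin{dfn}\label{family}
A \emph{degenerate family} over an open ball $\cU\subset X$ is a smooth map $(g,t)\mapsto(U_g(t),\Phi_g(t))$ from $\cU\times\R$ to $V^{2k+2}$ such that, for every $g\in\cU$, equations \eqref{abs}, \eqref{ext} hold, $\Phi_g\not\equiv0$, and
\begin{equation}\label{mean}
\int_\R\vartheta_g(t)\chi_g(t,x)\,dt=0\quad\text{in }\omega .
\end{equation}
The family and the weight $\vartheta_g$ must be of one of three types.
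\begin{itemize}
\item[(S)] \emph{Stationary.} $u$ and $\chi$ do not depend on $t$, and $\vartheta_g=\vartheta$. Either $k=0$, or $k=2$ and $v_1+iv_2=e^{i\theta t}y(x)$, $\psi_1+i\psi_2=e^{i\theta t}\tilde\psi(x)$, with $\theta\neq0$ real and $y\ne0$.
\item[(P)] \emph{Periodic.} $u$ has least period $T_g>0$, smooth in $g$, and $\vartheta_g(t)=\vartheta(t/T_g)$. The shift by $T_g$ fixes $\chi$ and acts on $(v_i)$ and $(\psi_i)$ by the same orthogonal matrix. The solutions $u_t,v_1,\dots,v_k$ are linearly independent.
\item[(C)] \emph{Connecting.} $k=0$, $u$ is a connecting orbit, and $\vartheta_g=1$. For some $\gamma>0$ and all $i,j\ge0$, locally uniformly in $g$,
\begin{equation}\label{growth}
\|D_g^i\partial_t^ju_g(t)\|\le C_{ij}(1+|t|)^i,\qquad \|D_g^i\partial_t^j\chi_g(t)\|\le C_{ij}e^{-\gamma|t|}.
\end{equation}
\end{itemize}
\end{dfn}

Theorem \ref{main} is the conjunction of the next two statements.

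\begin{thm}\label{reduction}
If the set of forces which are not Kupka--Smale is not thin, then a degenerate family exists.
\end{thm}

\begin{thm}[UCP from time averages]\label{nofamily}
No degenerate family exists.
\end{thm}

The rest of this section proves Theorem \ref{reduction}. We first need a selection lemma.

\begin{lem}\label{select}
Let $\mathcal Y,\mathcal Z$ be Banach spaces, with $\mathcal Y$ separable. Let $\cO\subset X\times\mathcal Y$ be open and $\cE:\cO\to\mathcal Z$ analytic, with $D_y\cE$ Fredholm at every zero of $\cE$. Then either the projection of $\cE^{-1}(0)$ to $X$ is thin, or there is an analytic map $y(g)$ on an open ball with $(g,y(g))\in\cO$ and $\cE(g,y(g))=0$.
\end{lem}

\begin{proof}
By separability the statement is local. The Lyapunov--Schmidt reduction makes $\mathcal Y$ and $\mathcal Z$ finite dimensional. Taking a sum of squares, we are left with one scalar equation $e(g,y)=0$ on a product of balls $\cV\times\cV'\subset X\times\R^n$. We use induction on $n$. The case $n=0$ is the definition of a thin set.

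Let $n\geq1$ and $e(g,y)=0$. If $e(g,\cdot)\equiv0$, then $g$ is a zero of $e(\cdot,y_0)$, where $y_0$ is the centre of $\cV'$. This is a problem with $n=0$. Otherwise $e(g,\cdot)$ vanishes to finite order at $y$. Then $(g,y)$ belongs to one of the sets $\{\partial_y^\beta e=0,\ \partial_{y_j}\partial_y^\beta e\ne0\}$. These are covered by countably many analytic graphs on which $y_j$ is a function of $g$ and the other $n-1$ coordinates. Apply the induction hypothesis to the restriction of $e$ to each graph. Either one of these countably many problems has a section, which is then a section for $e$, or all their projections are thin.
\end{proof}

\head{Proof of Theorem \ref{reduction}.} We cover the exceptional forces by the projections of countably many zero sets as in Lemma \ref{select}. We check that a section of any of them gives a degenerate family.

\step{1} \emph{Equations for nonhyperbolic critical elements.} For equilibria we work from $D(A)$ to $H$. For periodic orbits we put $s=t/T$ and work from the $1$-periodic functions in $H^1_{\rm loc}(\R;H)\cap L^2_{\rm loc}(\R;D(A))$ to those in $L^2_{\rm loc}(\R;H)$. The equation for $u$ is the stationary form of \eqref{abs} in the first case, and
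\[
T^{-1}u_s+\nu Au+B(u,u)=\PP(f_0+g)
\]
in the second. We supplement it as follows; $\mu$ lists the unknown real parameters.
\[
\begin{array}{llll}
\text{case}&\text{degeneracy}&\text{extra equation}&\mu\\ \hline
\text{S0}&\text{eigenvalue }0&\text{none}&\text{none}\\
\text{S2}&\text{eigenvalue }-i\theta\neq0&i\theta y+L_uy=0&\theta\\
\text{P0}&\text{multiplier $1$ not simple}&\text{none}&T\\
\text{P1}&\text{multiplier }-1&T^{-1}y_s+L_uy=0&T\\
\text{P2}&\text{multiplier }e^{i\theta},\ 0<\theta<\pi&T^{-1}(y_s+i\theta y)+L_uy=0&T,\theta
\end{array}
\]
The digit in the name of the case is $k$. In P1, $y$ is real and antiperiodic. In S2 and P2, $y$ is complex and is regarded as a pair of real fields. We impose the open conditions $y\ne0$ and, in the periodic cases, that $u$ have least period $1$. The latter is open because a limit of functions with periods $1/j_n$, $j_n\ge2$, is constant or has a period $1/j$ with $j\geq 2$.

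Write the system as $N(g,U,\mu)=0$, with $U=u$ or $U=(u,y)$. Let $\LL=D_UN$, and let $\LL^\dagger$ be its formal adjoint for the real $L^2$ pairing, acting between the same spaces. At a solution, both are compact perturbations of isomorphisms, hence Fredholm of index zero. The kernel of each is orthogonal to the range of the other. Therefore $\dim\ker\LL^\dagger=\dim\ker\LL$.

We claim that each degeneracy in the table gives $\Phi\ne0$ with
\begin{equation}\label{lagr}
\LL^\dagger\Phi=0,\qquad\langle\Phi,\partial_\mu N\rangle=0 .
\end{equation}
This is clear when $\dim\ker\LL$ exceeds the number of parameters. That is so in S0 by definition. In S2 the kernel contains $(0,y)$ and $(0,iy)$. In P1 it contains $U_s$ and $(0,y)$. In P2 it contains $U_s$, $(0,y)$ and $(0,iy)$. In P0, either $\dim\ker\LL\ge2$, or the linearized equation has a solution with $w(T)-w(0)=u_t(0)$. In that event $w-(t/T)u_t$ is periodic, and $\LL$ maps it to $-u_t/T$. Thus $\partial_TN$ is in the range of $\LL$, and any nonzero $\Phi\in\ker\LL^\dagger$ will do.

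\step{2} \emph{Sections give types (S) and (P).} Put $\cE=(N,\LL^\dagger\Phi,\langle\Phi,\partial_\mu N\rangle)$, with the further open condition $\Phi\ne0$. Up to finitely many rows and columns, its derivative in $(U,\mu,\Phi)$ is triangular with diagonal $\LL,\LL^\dagger$. Lemma \ref{select} therefore applies.

Given a section, differentiate $N=0$ in a direction $\dot g\in X$ and pair with $\Phi$. By \eqref{lagr}, the first component $\chi$ of $\Phi$ satisfies $\langle\chi,\dot g\rangle=0$. This is \eqref{mean}. Now return to the time $t$. Multiply $y$ and the corresponding component of $\Phi$ by $e^{i\theta t}$ in S2, and by $e^{i\theta t/T}$ in P2. We obtain solutions of \eqref{ext}, smooth in $(g,t)$ by Proposition \ref{flow}. In the periodic cases $u_t$ and the $v_i$ are independent, because Floquet solutions with distinct multipliers are independent.

\step{3} \emph{Equations for nontransversal orbits.} Let $u$ be a nontransversal connecting orbit between hyperbolic $\Gamma_\pm$. By Proposition \ref{decay}, \eqref{adj} has a solution $\varphi\not\equiv0$ which decays exponentially in $V$ at both ends. We sample at increasing times $t_n$, $n\in\mathbb Z$, and put $z_n=u(t_n)$, $\varphi_n=\varphi(t_n)$, $r_n=t_{n+1}-t_n$. With the adjoint evolution $K^\dagger$ of Proposition \ref{flow},
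\begin{equation}\label{seq}
z_{n+1}=\cS_g(r_n)z_n,\qquad\varphi_n=K^\dagger(r_n,z_n,g)\varphi_{n+1}.
\end{equation}
The times are fixed by phase conditions, with the sign $+$ for $n\ge0$ and $-$ for $n<0$:
\begin{equation}\label{phase}
r_n=1\ \text{ if $\Gamma_\pm$ is an equilibrium},\qquad \ell_\pm(z_{n+1})=b_\pm\ \text{ if $\Gamma_\pm$ is periodic}.
\end{equation}
Here $\{\ell_\pm=b_\pm\}$ is a hyperplane which $\Gamma_\pm$ crosses transversally at some point, and we use the successive crossings of $u$ near that point. We may take $\ell_\pm$ in a countable dense subset of $V^*$ and $b_\pm$ rational. Then $(z_n,r_n)$ has limits $(z_\pm,r_\pm)$, with $r_\pm>0$.

Regard \eqref{seq}, \eqref{phase} as an equation $\cE=0$. The unknown $(z_n,r_n)$ lies in the space of sequences having limits at both ends. The unknown $(\varphi_n)$ lies in the space defined by $e^{2\gamma|n|}\|\varphi_n\|_V\to0$, with $\gamma>0$ small and rational. With the natural supremum norms, both spaces are separable. The map $\cE$ is analytic where $\inf r_n>0$ and the flows, including the two limiting ones, are defined. This follows from Proposition \ref{flow}, since the closure of each sequence is compact. Let $\cO$ be the open subset where, in addition, the derivative of $\cE$ in the unknowns is Fredholm, $(\varphi_n)\ne0$, and
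\[
z_0\notin\{\cS_g(t)z_\pm:0\le t\le r_\pm\}.
\]

Our orbit gives a point of $\cO$. The last condition holds by uniqueness, so only the Fredholm property needs proof. The derivative is triangular. In the $(z,r)$ block, the linearized conditions \eqref{phase} determine the variations of $r_n$. What remains has the form treated in Lemma \ref{fred}. Its limiting operators have the nonzero spectrum of the linearized time-one or Poincar\'e maps of $\Gamma_\pm$, so they are hyperbolic. After conjugating by the weight and reversing $n$, the $\varphi$ block has the same form, with limits $e^{\mp2\gamma}K^\dagger(r_\pm,z_\pm,g)$. These compact operators have no spectrum on the unit circle for small $\gamma>0$. Only countably many maps $\cE$ have been used.

\step{4} \emph{Sections give type (C).} Take a section of one of these maps. Put $t_0=0$ and $t_{n+1}=t_n+r_n(g)$. For $t_n\le t\le t_{n+1}$ set
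\[
u_g(t)=\cS_g(t-t_{n-1})z_{n-1},\qquad\chi_g(t)=K^\dagger(t_{n+2}-t,u_g(t),g)\varphi_{n+2}.
\]
Since $\cS_g(r_\pm)z_\pm=z_\pm$, the points $z_\pm$ lie on critical elements. By the definition of $\cO$, $u_g$ is a connecting orbit. The two formulas remain valid, with $n$ fixed, for nearby $(g,t)$. Locally in $g$, their arguments stay near a compact subset of the domain of analyticity. Each derivative of $t_n$ in $g$ is $O(|n|)=O(1+|t|)$. The chain rule now gives \eqref{growth}.

Finally, $w=D_gu\,\dot g$ solves $w_t+L_uw=\PP\dot g$, so that $\frac d{dt}(\chi,w)_H=(\chi,\dot g)_{L^2}$. Integration over $\R$ and \eqref{growth} give \eqref{mean}. \qed

\section{Proof of Theorem \ref{nofamily}. Oscillating steady forces produce new vanishing averages}\label{sec4}

From now on, suppose that a degenerate family exists. By rescaling velocity and time, we take $\nu=\frac12$. Put $\cU_\infty=\cU\cap C_c^\infty(\omega)^d$, which is nonempty. Lemma \ref{interior} provides the smoothness in $x$ used below.

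\subsection{The space of vanishing averages}

An algebraic notation lets us treat all values of $k$ at once. Let $R$ be the commutative real algebra with basis $1,\varepsilon_1,\dots,\varepsilon_k$ and relations $\varepsilon_i\varepsilon_j=0$. Its dual $R^*$ is an $R$-module under $(a\Phi)(b)=\Phi(ab)$. Identify $U$ with the $R$-valued field $u+\sum\varepsilon_iv_i$. Identify $\Phi$ with the $R^*$-valued field given by $\Phi(1)=\chi$ and $\Phi(\varepsilon_i)=\psi_i$. Then \eqref{abs} and \eqref{ext} say exactly that $(U,\Phi)$ solves \eqref{NS} and \eqref{adj} in place of $(u,\varphi)$.

Let $\cA$ be the algebra of complex polynomials in the space-time derivatives of a formal field $u$. Let $\cA_\varphi$ be the $\cA$-module of expressions which are linear in the space-time derivatives of a formal field $\varphi$. In both we impose $\dv u=\dv\varphi=0$ and all derivatives of these relations. For $P\in\cA_\varphi$ define
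\begin{equation}\label{density}
[P]_g=P(U_g;\Phi_g)(1)=P(u;\chi)+\sum_{i=1}^k\frac{d}{d\epsilon}\Big|_{\epsilon=0}P(u+\epsilon v_i;\psi_i).
\end{equation}
This function of $(t,x)$ is independent of $t$ in type (S), $T_g$-periodic in type (P), and exponentially decaying in type (C). Set
\[
\cI=\Big\{P\in\cA_\varphi:\ \int_\R\vartheta_g(t)[P]_g(t,x)\,dt=0\ \text{ for all }x\in\omega,\ g\in\cU_\infty\Big\}.
\]
This is a complex vector space. By \eqref{mean}, and by the behaviour in $t$ just noted,
\begin{equation}\label{Ibasic}
\varphi_1,\dots,\varphi_d\in\cI,\qquad\partial_{x_j}\cI\subset\cI,\qquad\partial_t\cA_\varphi\subset\cI .
\end{equation}

\subsection{The formal response to a force $a\,e^{\eta\cdot x}$}

We use formal series $\sum_{j\le j_0}F^{(j)}(\eta)$. Each $F^{(j)}$ is homogeneous of degree $j$ in $\eta\in\C^d$. It is a polynomial in $\eta$, with coefficients in $\cA$ or $\cA_\varphi$, divided by a power of $\eta\cdot\eta$. Put $\nabla_\eta=\eta+\nabla$ and $\Delta_\eta=\eta\cdot\eta+2\eta\cdot\nabla+\Delta$. The operator $\Delta_\eta$ is invertible on such series, by a Neumann expansion.

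Let $a\in\C^d$. We write the variations of $u$ and $\varphi$ caused by the force $ae^{\eta\cdot x}$ as $We^{\eta\cdot x}$ and $Ze^{\eta\cdot x}$. Linearizing \eqref{NS}, \eqref{adj} and taking divergences gives
\begin{subequations}\label{formal}
\begin{align}
\tfrac12\Delta_\eta W&=\partial_tW+(u\cdot\nabla_\eta)W+(W\cdot\nabla)u-a+\nabla_\eta\Pi,\label{W}\\
\Delta_\eta\Pi&=\eta\cdot a-2\,\partial_iu_j\,\nabla_{\eta,j}W_i,\label{Pi}\\
\tfrac12\Delta_\eta Z&=-\partial_tZ-(u\cdot\nabla_\eta)Z+Z_j\nabla u_j-2(E\varphi)W+\nabla_\eta\Xi,\label{Z}\\
\Delta_\eta\Xi&=\partial_iu_j\,\nabla_{\eta,j}Z_i-\nabla_\eta\cdot\big(Z_j\nabla u_j-2(E\varphi)W\big).\label{Xi}
\end{align}
\end{subequations}
Apply $\Delta_\eta$ to \eqref{W} and \eqref{Z}, and eliminate the pressures. The result has the form
\begin{equation}\label{iter}
(W,Z)=(\eta\cdot\eta)^{-2}\big(\mathcal Q(\eta)(W,Z)+\mathcal F(\eta)\big).
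\end{equation}
Here $\mathcal Q$ is a linear differential operator, polynomial of degree at most $3$ in $\eta$. The source $\mathcal F$ is quadratic in $\eta$ and linear in $a$. Iteration gives a unique formal solution, linear in $a$.

This solution is formally solenoidal. Indeed, the divergence $\rho$ of $W$ or $Z$ satisfies $\frac12\Delta_\eta\rho=\pm(\partial_t+u\cdot\nabla_\eta)\rho$, and comparing top degrees gives $\rho=0$.

For $P$ in $\cA$ or $\cA_\varphi$, let $\delta P$ be the linearization of $P$ in the direction $(W,Z)$, where spatial derivatives act on $W$ and $Z$ as $\nabla_\eta$. Thus $\delta u=W$, $\delta\varphi=Z$, $\delta\nabla=\nabla_\eta\delta$, and $\delta$ obeys the Leibniz rule.

\begin{prop}\label{closure}
Let $P\in\cI$. Write any homogeneous term of $\delta P$ as a polynomial in $\eta$ over a power of $\eta\cdot\eta$. Then all coefficients of that polynomial belong to $\cI$.
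\end{prop}

\begin{proof}
Fix $g\in\cU_\infty$, a ball $O\Subset\omega$, and $\varrho\in C_c^\infty(\omega)$ equal to $1$ on $O$. For $\xi\in\R^d\setminus\{0\}$ and $\lambda\geq1$, put $\dot g_\lambda=\varrho\,a\,e^{i\lambda\xi\cdot x}$. Extend derivatives in $g$ to complex directions by linearity, and set
\[
W_\lambda=e^{-i\lambda\xi\cdot x}D_gU\,\dot g_\lambda,\qquad Z_\lambda=e^{-i\lambda\xi\cdot x}D_g\Phi\,\dot g_\lambda .
\]
On $\R\times O$ this pair satisfies \eqref{iter}, with $\eta=i\lambda\xi$ and with the coefficients evaluated at $(U_g,\Phi_g)$.

\step{1} \emph{The formal series is a weak asymptotic expansion.} Say that a family of functions is \emph{weakly $O(\lambda^j)$} if its pairing with each fixed test function is $O(\lambda^j)$. In types (S) and (P), the test functions are those of $C_c^\infty(\R\times O)$. In type (C) they are smooth and supported in $\R\times K$ for some compact $K\subset O$. For the first component, all their derivatives are required to decrease rapidly in $t$. For the second component, all their derivatives may grow polynomially.

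Since $\dot g_\lambda$ is bounded in $X$, the pair $(W_\lambda,Z_\lambda)$ is weakly $O(1)$; in type (C) this uses \eqref{growth}. Weak bounds are preserved by differentiation and by multiplication by derivatives of $U_g$. Multiplication by a derivative of $\Phi_g$ turns a bound of the first kind into one of the second kind. So $(\eta\cdot\eta)^{-2}\mathcal Q(\eta)$ improves weak bounds by a factor $\lambda^{-1}$.

Iterate \eqref{iter} $N$ times. The explicit terms are those of the formal iteration, and the remainder is weakly $O(\lambda^{-N})$. Hence $(W_\lambda,Z_\lambda)$ has the weak asymptotic expansion $(W,Z)(i\lambda\xi)$. Since $P$ is linear in $\varphi$, it follows that
\begin{equation}\label{expansion}
e^{-i\lambda\xi\cdot x}D_g[P]_g\,\dot g_\lambda\ \sim\ \sum_j\lambda^j\,[(\delta P)^{(j)}(i\xi)]_g
\end{equation}
against test functions of the second kind.

\step{2} \emph{Differentiation of the vanishing average.} For real $\dot g\in C_c^\infty(\omega)^d$ and small $s$, we have $g+s\dot g\in\cU_\infty$. By Lemma \ref{interior}, we may differentiate the identity defining $\cI$ at $s=0$. By linearity,
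\[
\int_\R\vartheta_g\,D_g[P]_g\,\dot g_\lambda\,dt=c_\lambda\,e(x)\qquad\text{in }\omega.
\]
The right side comes from the variation of $\vartheta_g$ and occurs only in type (P). There $c_\lambda=D_gT\,\dot g_\lambda$ is bounded, and $e$ is smooth and independent of $\lambda$.

Multiply by $b(x)e^{-i\lambda\xi\cdot x}$, with $b\in C_c^\infty(O)$, and integrate in $x$. The right side is $O(\lambda^{-N})$ for every $N$. By \eqref{expansion},
\[
\iint\vartheta_g(t)\,b(x)\,[(\delta P)^{(j)}(i\xi)]_g\,dt\,dx=0\quad\text{for every }j.
\]
Since $b$, $O$ and $g$ are arbitrary, $(\delta P)^{(j)}(i\xi)\in\cI$ for every real $\xi\neq0$. The coefficients of the numerator are linear combinations of its values, so they belong to $\cI$.
\end{proof}

\section{Proof of Theorem \ref{nofamily}, continued. All moments of the adjoint strain vanish}\label{sec5}

\begin{thm}\label{moments}
For every $F\in\cA$, all entries of $F\,E\varphi$ belong to $\cI$.
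\end{thm}

\noindent\textbf{Orientation:} The proof is algebraic. It uses only \eqref{Ibasic} and Proposition \ref{closure}. When $\eta$ is large in a complex null direction, \eqref{formal} reduces to scalar equations in one derivative (Step 1). A few terms of their solutions generate all moments in that direction (Steps 2 and 3). Comparing two null directions gives all spatial derivatives (Steps 4 and 5). One more coefficient gives the time derivatives (Step 6).

\step{1} \emph{Reduction along a null vector.} Call $m\in\C^d\setminus\{0\}$ \emph{null} if $m\cdot m=0$. Put $m^*=\bar m/|m|^2$, so that $m^*$ is null and $m\cdot m^*=1$. Write
\[
\partial=\partial_m=m\cdot\nabla,\qquad q=q_m=m\cdot u,\qquad p=p_m=m\cdot(E\varphi)m=\partial(m\cdot\varphi),
\]
and denote $\partial$ also by a prime. Let $\cR_m=\C[q,q',q'',\dots]\subset\cA$. Substitute
\[
\eta=\tau m+\zeta m^*,\qquad a=\tau^2\zeta^{-1}m-\tau m^*.
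\]
Then $\eta\cdot\eta=2\tau\zeta$ and $\eta\cdot a=0$. Every homogeneous term becomes a Laurent polynomial in $\tau,\zeta$. By Proposition \ref{closure} and linearity in $a$,
\begin{equation}\label{rule}
P\in\cI\quad\Longrightarrow\quad\text{the coefficient of each }\tau^i\zeta^j\text{ in }\delta P\text{ belongs to }\cI .
\end{equation}

Let $\sD=\zeta+\partial=m\cdot\nabla_\eta$. The operators $\sD$ and $\sD\pm q$ are invertible on Laurent series in $\zeta^{-1}$. Up to terms free of $\tau$, we have $\Delta_\eta=2\tau\sD$, $\nabla_\eta=\tau m$ and $u\cdot\nabla_\eta=\tau q$. Thus $\Delta_\eta^{-1}$ lowers the degree in $\tau$ by one, and iterating \eqref{formal} never raises it. Since $a$ has degree $2$ in $\tau$, the series $W,\Pi,Z,\Xi$ have degree at most $1$. Write $W=\tau W^1+W^0+\cdots$, and similarly for the others.

The coefficient of $\tau^2$ in \eqref{W} is
\begin{equation}\label{topW}
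(\sD-q)W^1=(\Pi^1-\zeta^{-1})m .
\end{equation}
Hence $W^1=-hm$ for a scalar series $h$. The coefficient of $\tau^2$ in \eqref{Pi} then gives $\sD\Pi^1=q'h$. Applying $\sD$ to \eqref{topW} yields $\sD(\sD-q)h+q'h=1$, that is, $(\sD-q)\sD h=1$.

In the same way, \eqref{Z} gives $(\sD+q)Z^1=\Xi^1m$, so $Z^1=-\hat hm$ for a scalar series $\hat h$. Equation \eqref{Xi} gives $2\sD\Xi^1=-q'\hat h+q'\hat h-2ph$. Therefore
\begin{equation}\label{oneD}
(\sD-q)\sD h=1,\qquad\sD(\sD+q)\hat h=ph .
\end{equation}
The coefficients of $\tau$ in $\nabla_\eta\cdot W=\nabla_\eta\cdot Z=0$ give $m\cdot W^0=\sD h$ and $m\cdot Z^0=\sD\hat h$. So, modulo negative powers of $\tau$,
\[
\delta q=\sD h,\qquad\delta(m\cdot\varphi)=\sD\hat h,\qquad\delta p=\sD^2\hat h .
\]

\step{2} \emph{The first coefficients.} In Steps 2 and 3 we discard negative powers of $\tau$. Put $S=q'-\frac12q^2$, so that $\cR_m=\C[q,S,S',\dots]$. By \eqref{oneD}, $\delta S=(\sD-q)\delta q=1$. Hence $\delta(\partial^jS)=\zeta^j$ for all $j\geq0$.

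The coefficients of $\delta q=\sum_{j\ge0}\kappa_j\zeta^{-1-j}$ satisfy $\kappa_0=1$ and $\kappa_{j+1}=(q-\partial)\kappa_j$. Thus
\[
\delta q=\zeta^{-1}+q\zeta^{-2}+(\tfrac12q^2-S)\zeta^{-3}+(S'-2qS)\zeta^{-4}+\cdots .
\]
The coefficients of $h=\sum_{j\ge0}h_j\zeta^{-2-j}$ satisfy $h_j=\kappa_j-h_{j-1}'$. So $h_0=1$, $h_1=q$ and $h_2=q^2-2q'$. By induction, for $j\ge1$, $h_j$ equals $(-1)^{j-1}j\,\partial^{j-1}q$ plus a polynomial in lower derivatives of $q$. Consequently
\begin{equation}\label{generate}
\text{the $h_j$ generate the algebra }\cR_m .
\end{equation}

The second equation in \eqref{oneD} reads $\delta p=ph-q\,\sD^{-1}\delta p-q'\,\sD^{-2}\delta p$. For $\delta p=\sum_{j\ge0}\varpi_j\zeta^{-2-j}$, it gives $\varpi_0=p$, $\varpi_1=pq-qp=0$, and $\varpi_2=p(q^2-2q')+qp'-q'p$. Hence
\[
\delta p=p\zeta^{-2}+(qp'-3pS-\tfrac12pq^2)\zeta^{-4}+\cdots,\qquad\delta(p')=p\zeta^{-1}+p'\zeta^{-2}+\cdots .
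\]

For $j\ge1$, let $\delta_jP$ be the coefficient of $\tau^0\zeta^{-j}$ in $\delta P$. Each $\delta_j$ obeys the Leibniz rule, preserves $\cI$ by \eqref{rule}, and annihilates every $G\in\C[S,S',\dots]$. For such $G$ and $l\geq0$, the expansions above give
\begin{subequations}
\begin{align}
\delta_1(pq^lG)&=l\,pq^{l-1}G,\qquad\delta_1(p'qG)=p'G+pqG,\label{d1}\\
\delta_2(pq^lG)&=(l+1)pq^lG,\qquad\delta_2(p'q^lG)=(l+1)p'q^lG,\label{d2}\\
\delta_3(pq^lG)&=\tfrac l2\,pq^{l+1}G-l\,pq^{l-1}SG,\label{d3}\\
\delta_4(pq^lG)&=p'q^{l+1}G+l\,pq^{l-1}S'G-(2l+3)pq^lSG-\tfrac12pq^{l+2}G.\label{d4}
\end{align}
\end{subequations}
If a sum of eigenvectors of $\delta_2$ with distinct eigenvalues lies in $\cI$, then so does each summand. We refer to this as \emph{separation}.

\step{3} \emph{We show that $p\,\cR_m\subset\cI$.} Let $\cG$ be the space of those $G\in\C[S,S',\dots]$ for which $pq^lG\in\cI$ for all $l\ge0$.

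First, $1\in\cG$. Indeed, $p\in\cI$ by \eqref{Ibasic}. The three terms of $\delta_4p=p'q-3pS-\frac12pq^2$ have eigenvalues $2,1,3$, so $pq^2\in\cI$ by separation. Then \eqref{d1} gives $pq\in\cI$. Formula \eqref{d3} and separation give $pq^l\in\cI$ for all $l\geq3$, by induction.

Now let $G\in\cG$. By \eqref{d3}, $SG\in\cG$. The last two terms of \eqref{d4} are therefore in $\cI$. The first two have eigenvalues $l+2$ and $l$, so $p'q^{l+1}G\in\cI$ for all $l\ge0$. By \eqref{d1}, $p'G\in\cI$ as well. Finally,
\[
pq^lG'=\partial(pq^lG)-p'q^lG-l\,pq^{l-1}(S+\tfrac12q^2)G\in\cI .
\]
So $\cG$ is invariant under $\partial$ and under multiplication by $S$. Taking commutators, it is invariant under multiplication by every $\partial^jS$. Hence $\cG=\C[S,S',\dots]$, as required.

\step{4} \emph{Two null directions.} For a null vector $n$, put
\[
\cJ_n=\{Q\in\cA_\varphi:\ Q\,\cR_n\subset\cI\}.
\]
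Then $p_n\in\cJ_n\subset\cI$. Suppose that $n$ is not parallel to $m$. Since $d\le3$, there is no plane consisting of null vectors, so $c=m\cdot n\ne0$.

Let $Q\in\cJ_n$ and $F\in\cR_n$. For every $M$, the element $QF\,\partial_n^Mq_n$ lies in $\cI$. We compute its variation with the substitution of Step 1, still made with $m$:
\[
\delta(QF\,\partial_n^Mq_n)=QF\,(c\tau+\zeta\,n\cdot m^*+\partial_n)^M(n\cdot W)+\delta(QF)\,\partial_n^Mq_n .
\]
The degree in $\tau$ of the last term is bounded independently of $M$. Also $n\cdot W=-c\tau h+n\cdot W^0+\cdots$. For all large $M$, the coefficients of $\tau^{M+1}$ and $\tau^M$ are thus
\[
-c^{M+1}QF\,h\qquad\text{and}\qquad c^MQF\,\big(n\cdot W^0-M(\zeta\,n\cdot m^*+\partial_n)h\big).
\]
Apply \eqref{rule} with two different values of $M$. Since $F$ is arbitrary, we conclude that
\begin{equation}\label{mult}
r\cJ_n\subset\cJ_n\quad\text{for every coefficient $r$ of the series }h,\ \partial_nh,\ n\cdot W^0 .
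\end{equation}

\step{5} \emph{Spatial derivatives.} By \eqref{generate} and \eqref{mult}, $\cR_m\cJ_n\subset\cJ_n\subset\cI$. Hence $\cJ_n\subset\cJ_m$. By symmetry, all the spaces $\cJ_n$ coincide; call the common space $\cJ$. Consider the algebra
\[
\cM=\{r\in\cA:\ r\cJ\subset\cJ\}.
\]
It contains every $\cR_m$. It contains $\partial_nh_j$ for every null $n$, by \eqref{mult} or, when $n$ is parallel to $m$, trivially. Null vectors span $\C^d$. So $\cM$ contains the components of $u$ and, by \eqref{generate} and the Leibniz rule, all of $\partial_{x_i}\cR_m$.

We now use the following observation. Let $\partial_*$ be one of $\partial_t,\partial_{x_1},\dots,\partial_{x_d}$. Then
\begin{equation}\label{deriv}
\partial_*\cR_m\subset\cM\quad\Longrightarrow\quad\partial_*\cM\subset\cM .
\end{equation}
Indeed, for $Q\in\cJ$ and $F\in\cR_m$, we have $(\partial_*Q)F=\partial_*(QF)-Q\,\partial_*F\in\cI$ by \eqref{Ibasic}. So $\partial_*\cJ\subset\cJ$. For $r\in\cM$ it follows that $Q\,\partial_*r=\partial_*(Qr)-(\partial_*Q)r\in\cJ$.

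By \eqref{deriv}, $\cM$ contains the algebra $\cA_x$ generated by all spatial derivatives of $u$.

\step{6} \emph{Time derivatives.} Expand \eqref{W}, \eqref{Pi} by total degree in $(\tau,\zeta)$. Since $a$ is homogeneous of degree one and $\eta\cdot a=0$,
\[
W^{(-1)}=-\frac a{\tau\zeta},\qquad W^{(-2)}=-\frac{(u\cdot\eta)\,a}{(\tau\zeta)^2}.
\]
As $\partial_tW^{(-1)}=0$, the term $W^{(-3)}$ has coefficients in $\cA_x$. The first time derivative occurs in the next term:
\[
W^{(-4)}=-\frac{(u_t\cdot\eta)\,a}{(\tau\zeta)^3}+\text{terms with coefficients in }\cA_x .
\]
Thus the coefficient of $\zeta^{-4}$ in $n\cdot W^0$ is $-c\,\partial_tq_m$ modulo $\cA_x$. By \eqref{mult}, $\partial_tq_m\in\cM$. Since $\cM$ is an algebra invariant under spatial derivatives, $\partial_t\cR_m\subset\cM$. By \eqref{deriv}, $\cM=\cA$.

We have shown that $F\,m\cdot(E\varphi)m\in\cI$ for every $F\in\cA$ and every null $m$. The tensors $m\otimes m$ span the complex symmetric traceless matrices, and $E\varphi$ is symmetric and traceless. Theorem \ref{moments} follows. \qed

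\section{Completion of the proof of Theorem \ref{nofamily}. From moments to the overdetermined adjoint problem}\label{sec6}

Fix one $g\in\cU_\infty$. For a field $w$, let $Jw(t,x)\in\R^N$ be the list of its space-time derivatives of orders $0$ to $3$. For fixed $x$, the curve $Ju(\cdot,x)$ is bounded, by Lemma \ref{interior}. Polynomials are dense in $C^1$ on cubes. So Theorem \ref{moments} and \eqref{density} give, for every $x\in\omega$ and every $F\in C^1(\R^N)$,
\begin{equation}\label{allF}
\int_\R\vartheta_g(t)\Big(F(Ju)\,E\chi+\sum_{i=1}^kDF(Ju)[Jv_i]\,E\psi_i\Big)(t,x)\,dt=0 .
\end{equation}
We shall deduce that
\begin{equation}\label{strain0}
E\chi=E\psi_1=\dots=E\psi_k=0\quad\text{on }\R\times\omega .
\end{equation}

\step{1} \emph{Independence of jets.} Let $(w_i)$ be the list $u_t,v_1,\dots,v_k$, with $u_t$ omitted in type (S). It consists of at most three independent solutions of the linearized equation. By Theorem \ref{UCP1} and Proposition \ref{flow}(iii), they are independent on every nonempty open subset of $\R\times\omega$. We claim that the vectors $Jw_i(t,x)$ are independent on a dense open set.

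Let $\mathcal K_j(t,x)$ be the space of constant vectors $c$ such that $\sum c_iw_i$ and its derivatives of order at most $j$ vanish at $(t,x)$. On a dense open set, the dimensions of $\mathcal K_0\supset\dots\supset\mathcal K_3$ are locally constant. Suppose that $\mathcal K_3\ne0$ on a ball in that set. Then $\mathcal K_j=\mathcal K_{j+1}\ne0$ there for some $j\le2$. Differentiate the relations satisfied by a smooth section of $\mathcal K_j$. Since it is also a section of $\mathcal K_{j+1}$, its first derivatives are sections of $\mathcal K_j$. Hence $\mathcal K_j$ is a constant subspace on the ball, which contradicts independence.

\step{2} \emph{Type (S).} The bracket in \eqref{allF} does not depend on $t$, so it vanishes identically. The choice $F=1$ gives $E\chi=0$. Linear functions $F$ and Step 1 give $E\psi_i=0$ on a dense set. This proves \eqref{strain0}.

\step{3} \emph{Types (P) and (C): jets separate the points of the orbit.} Let $\tilde u$ be $u$ itself or, in type (C), a solution parametrizing $\Gamma_-$ or $\Gamma_+$. We claim that, for $(t,x)$ in a residual subset of $\R\times\omega$ and for all $t'\in\R$,
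\begin{equation}\label{inj}
Ju(t,x)=J\tilde u(t',x)\quad\Longrightarrow\quad u(t)=\tilde u(t')\text{ in }V.
\end{equation}
The set where $u_t(t,x)\ne0$ is open and dense, as noted in Step 1. Suppose that \eqref{inj} fails at one of its points. Then there are rational intervals $I\ni t$ and $I'\ni t'$, a rational ball $O\ni x$, and an index $j$, such that $u(I)\cap\tilde u(\overline{I'})=\emptyset$ and $\partial_t\tilde u_j\ne0$ on $\overline{I'}\times O$. There are countably many such choices. It suffices to show that each relatively closed set
\[
\{(t,x)\in I\times O:\ Ju(t,x)=J\tilde u(\sigma,x)\text{ for some }\sigma\in\overline{I'}\}
\]
has empty interior.

Suppose it contains a ball. There the equation $\tilde u_j(\sigma,x)=u_j(t,x)$ determines $\sigma$ uniquely, as a smooth function of $(t,x)$. Differentiate this equation. Since the first derivatives of $u$ at $(t,x)$ equal those of $\tilde u$ at $(\sigma,x)$, we get $\sigma_t=1$ and $\nabla\sigma=0$. So $u(t,x)=\tilde u(t+c,x)$ on the ball, for a constant $c$. The force does not depend on time, so the difference of these two solutions satisfies a system as in Theorem \ref{UCP1}. Hence $u(t)=\tilde u(t+c)$ in $\Omega$ for some $t\in I$ with $t+c\in\overline{I'}$. This is a contradiction.

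\step{4} \emph{Types (P) and (C): localization.} Let $(t_0,x_0)$ satisfy the conclusions of Steps 1 and 3. Such points are dense. Write $\beta(t)=Ju(t,x_0)$.

In type (P), \eqref{inj} shows that $\beta(t)=\beta(t_0)$ only if $t\in t_0+T_g\mathbb Z$. In type (C), the orbit is injective and disjoint from $\Gamma_\pm$, by uniqueness. So $\beta(t)=\beta(t_0)$ only if $t=t_0$. Moreover, by the uniform bounds of Lemma \ref{interior} and the Arzel\`a--Ascoli theorem, every limit point of $\beta$ as $t\to\pm\infty$ is a jet at $x_0$ of a solution on $\Gamma_\pm$. By \eqref{inj}, it differs from $\beta(t_0)$. In both types, therefore, $\beta(t)$ is close to $\beta(t_0)$ only when $t$ is close to $t_0$, modulo the period in type (P).

By Step 1, the map
\[
(t,y_1,\dots,y_k,y')\longmapsto\beta(t)+\sum_{i=1}^ky_i\,Jv_i(t,x_0)+y'
\]
defines coordinates near $\beta(t_0)$, if $y'$ ranges over a suitable complementary subspace. In these coordinates take $F=\rho(t)\rho_1(y,y')$, and then $F=y_i\,\rho(t)\rho_1(y,y')$. Here $\rho$ is any test function supported near $t_0$, and $\rho_1$ is a cutoff with small support, equal to $1$ near the origin. In type (P), \eqref{allF} is an integral over one period. We obtain
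\[
\int\rho(t)E\chi(t,x_0)\,dt=0,\qquad\int\rho(t)E\psi_i(t,x_0)\,dt=0 .
\]
Thus $E\chi$ and all $E\psi_i$ vanish at $(t_0,x_0)$. By density, \eqref{strain0} holds.

\step{5} \emph{Unique continuation.} Each $\psi_i$ solves \eqref{adj}. By \eqref{strain0} and Theorem \ref{UCP2}, $\psi_i=0$. Then \eqref{ext} shows that $\chi$ solves \eqref{adj} too, so $\chi=0$. This contradicts $\Phi_g\not\equiv0$. Theorem \ref{nofamily} is proved, and with it Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{cor}. Smallness of thin sets}\label{sec7}

We may assume that $\mathcal N$ is a countable union of sets $\mathcal Z=\{g\in\cV:e(g)=0\}$, with $e\not\equiv0$ analytic on the ball $\cV$.

(i) The set $\mathcal Z\cap Y$ is relatively closed in $\cV\cap Y$. If it had an interior point in $Y$, all derivatives of $e$ at that point would vanish on $Y$, hence on $X$. This would force $e\equiv0$. So $\mathcal N\cap Y$ is meagre in $Y$.

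(ii) The Cameron--Martin space is dense in $X$. Choose in it a countable set of nonzero vectors $b$ which is dense in $X$. Let $\mathcal Z_b$ be the Borel set of $g\in\mathcal Z$ at which some derivative of $e$ along $b$ is nonzero. These sets cover $\mathcal Z$. Each $\mathcal Z_b$ meets every line parallel to $b$ in a countable set. The conditional measures on these lines are nondegenerate Gaussians, so $\mathcal Z_b$ has measure zero.

(iii) By (i), the set of $g\in Y$ with $sg\notin\mathcal N$ for all rational $s\ne0$ is residual. For such $g$, the function $s\mapsto e(sg)$ is analytic and not identically zero on the interval $\{s:sg\in\cV\}$, whenever that interval is nonempty. It therefore has countably many zeros.

(iv) Rescaling velocity and time turns the pair $(\nu,g)$ into $(1,\nu^{-2}g)$. Apply (iii) with viscosity $1$. \qed

\appendix

\section{Auxiliary results: analytic dependence, adjoint solutions, Fredholm operators, interior regularity}\label{appA}

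The facts collected here are standard. We indicate how they apply in our setting.

\begin{prop}\label{flow}
For $r>0$, let $K^\dagger(r,z,g)$ be the map $\varphi(r)\mapsto\varphi(0)$ for \eqref{adj} along $u(t)=\cS_g(t)z$.
\begin{enumerate}[(i)]
\item The set of $(r,z,g)\in(0,\infty)\times V\times X$ for which $u$ exists on $[0,r]$ is open. On it, $\cS_g(r)z\in V$ and $D\cS_g(r)(z),\,K^\dagger(r,z,g)\in\mathcal L(V)$ are analytic.
\item Along a solution defined for all $t\in\R$, these two operators extend to bounded maps $H\to V$ and are adjoint to each other in $H$. In particular they are compact on $V$.
\item Solutions on $\R$ of \eqref{abs}, and of its linearization, are determined by their value at one time.
\end{enumerate}
\end{prop}

For (i), rescale $[0,r]$ to $[0,1]$ and work in $\mathbb E=H^1(0,1;H)\cap L^2(0,1;D(A))\subset C([0,1];V)$. Since $D(A)\subset L^\infty$, the bilinear terms of \eqref{abs} and \eqref{adj} are bounded from $\mathbb E\times\mathbb E$ to $L^2(0,1;H)$. The equations are polynomial in the unknowns and in $1/r$. By maximal $L^2$-regularity, their linearizations, with initial or final data, are isomorphisms onto $L^2(0,1;H)\times V$. The analytic implicit function theorem applies. Part (ii) is parabolic smoothing and duality \cite[Ch.~7]{He1}. Part (iii) is forward and backward uniqueness \cite{BaT}.

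\begin{prop}\label{decay}
Along a nontransversal connecting orbit between hyperbolic critical elements, \eqref{adj} has a nonzero solution on $\R$ which decays exponentially in $V$ as $t\to\pm\infty$.
\end{prop}

This is the usual adjoint criterion; compare \cite{BP,BJR}. Sample the orbit as in \eqref{phase}, and let $K_n=D\cS_g(r_n)(z_n)$. For small $\gamma>0$ and large $n_0$, the sequences $(e^{-\gamma}K_n)_{n\ge n_0}$ and $(e^{\gamma}K_n)_{n\le-n_0}$ have exponential dichotomies \cite[\S7.6]{He1}. The stable spaces of the first are the tangent spaces to $W^s_{\rm loc}(\Gamma_+)$. The unstable spaces of the second are the tangent spaces to $W^u_{\rm loc}(\Gamma_-)$.

Nontransversality gives a nonzero functional $\ell_{n_0}\in V^*$ annihilating the former space and the image of the latter. It extends to a sequence with $\ell_n=\ell_{n+1}K_n$. Forward, this uses the isomorphisms induced by $K_n$ on the finite-dimensional quotients by the stable spaces. The two dichotomies give exponential decay at both ends. By Proposition \ref{flow}(ii), $\ell_n=(\varphi(t_n),\cdot)_H$ for a solution $\varphi$ of \eqref{adj} with the same decay in $V$.

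\begin{lem}\label{fred}
Let $K_n\in\mathcal L(V)$ be compact, with $K_n\to K_\pm$ in norm as $n\to\pm\infty$. Suppose that $K_\pm$ have no spectrum on the unit circle. Then $(z_n)\mapsto(z_{n+1}-K_nz_n)$ is Fredholm on the sequences tending to zero, and on the sequences having limits at both ends.
\end{lem}

\begin{proof}
Consider null sequences first. Modulo a compact operator, we may take $K_0=0$ and $K_n=K_\pm$ for $\pm n>0$. The operator then splits into two half-line operators with constant hyperbolic coefficients. The right one is injective, and its range has codimension equal to the unstable dimension of $K_+$. The left one is onto, and its kernel is isomorphic to the unstable space of $K_-$. Both dimensions are finite. On convergent sequences modulo null sequences, the operator induces the invertible maps $I-K_\pm$.
\end{proof}

\begin{lem}\label{interior}
Consider a degenerate family, $g\in\cU_\infty$ and $\dot g\in C_c^\infty(\omega)^d$. For small $s$, the fields $U_{g+s\dot g}$ and $\Phi_{g+s\dot g}$ are smooth in $(s,t,x)$ for $x\in\Omega$. In type (C), their derivatives in $(s,t)$ obey \eqref{growth} in $C^l(K)$, for every $l$ and every compact $K\subset\Omega$.
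\end{lem}

\begin{proof}
Suppose that all derivatives in $(s,t)$ obey the stated bounds in $H^\sigma_{\rm loc}(\Omega)$. This holds for $\sigma=1$ by definition. For $d\le3$ and $\sigma\ge1$, the product $(a,b)\mapsto a\nabla b$ is continuous from $H^\sigma_{\rm loc}\times H^\sigma_{\rm loc}$ to $H^{\sigma-3/2}_{\rm loc}$. Differentiate the equations in $(s,t)$, and move the time derivative and the quadratic terms to the right side. The force is smooth, so the interior estimate for the stationary Stokes system gives bounds in $H^{\sigma+1/2}_{\rm loc}$. The Leibniz rule preserves the weights in \eqref{growth}, apart from polynomial factors multiplying $e^{-\gamma|t|}$. These are absorbed by replacing $\gamma$ with $\gamma/2$ once, at the end. Induction on $\sigma$ finishes the proof.
\end{proof}

\section{Proofs of the unique continuation properties}\label{appB}

\head{Proof of Theorem \ref{UCP1}.} Put $\Theta_{ij}=\partial_iw_j-\partial_jw_i$. Taking the curl removes the pressure, and $\Delta w_j=\partial_i\Theta_{ij}$. So, on compact sets,
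\begin{equation}\label{ineq}
|(\pm\partial_t-\nu\Delta)\Theta|+|\Delta w|\le C(|\nabla\Theta|+|\nabla w|+|w|).
\end{equation}
Let $x_0$ be the centre of $O$, let the closed ball of radius $R$ about $x_0$ lie in $\Omega$, and let $t_0\in I$. Put $\rho=R^2-|x-x_0|^2-\beta(t-t_0)^2$, with $\beta$ so large that $\{\rho\ge0\}\Subset I\times\Omega$.

We use the classical Carleman estimates \cite{Ho,Ya}. Let $\phi=e^{\Lambda\rho}$ with $\Lambda$ large, and let $\mathcal P$ be $\Delta$ or $\pm\partial_t-\nu\Delta$. Then, in space-time $L^2$ norms,
\[
s\|e^{s\phi}\nabla z\|^2+s^3\|e^{s\phi}z\|^2\le C\|e^{s\phi}\mathcal Pz\|^2
\]
for all large $s$ and all smooth $z$ supported in a fixed compact set on which $\nabla_x\rho\ne0$.

Multiply $w$ and $\Theta$ by a cutoff equal to $0$ for $\rho\le\epsilon$ and to $1$ for $\rho\ge2\epsilon$. The products vanish near $x=x_0$. Apply the elliptic estimate to the first and the parabolic estimate to the second, and add. For large $s$, the right side of \eqref{ineq} is absorbed. The commutator terms are supported in $\{\rho\le2\epsilon\}$. Letting $s\to\infty$ gives $w=0$ on $\{\rho>2\epsilon\}$. Since $\epsilon$ and $t_0$ are arbitrary, $w=0$ for $t\in I$ and $|x-x_0|<R$. A chain of balls completes the proof. \qed

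\head{Proof of Theorem \ref{UCP2}.} Let $O\subset\omega$ be a ball. On $\R\times O$, the field $\varphi$ equals a rigid motion $r(t,x)=c(t)+M(t)x$, with $M$ skew-symmetric. There \eqref{adj} reduces to $r_t=\nabla\pi$, so $M$ is constant. Hence $r$ satisfies the differential equations in \eqref{adj} on all of $\R\times\Omega$, with pressure $c'(t)\cdot x$. Theorem \ref{UCP1}, applied to $\varphi-r$, gives $\varphi=r$ in $\R\times\Omega$. An affine field which vanishes on $\partial\Omega$ is zero. \qed

\end{document}
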